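\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tmix}{t_{mix}}

\begin{document}

\title[Mixing Times for Random Triangle-Free Graphs]{Mixing Times for Random Triangle-Free Graphs via Aggregate Path Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60J27; Secondary 05C80, 60K35, 68W20}

\begin{abstract}
We locate the transition from rapid to slow mixing for the Glauber dynamics of the random graph $G(n,p)$ conditioned to be triangle-free. For $p\sim c/\sqrt n$ it occurs at an explicit constant $c_s\approx 3.350$. If $c<c_s$, the dynamics mixes from every initial graph in order $n^2\log n$ updates. If $c>c_s$, it needs $e^{\Omega(\sqrt n)}$ updates. Previously, rapid mixing was known for $c<1/\sqrt2$ and slow mixing for sufficiently large $c$. We identify $c_s$ as the first value at which the mean-field equation of the model has a nonconstant solution. Rapid mixing is proved by a form of aggregate path coupling in which disagreements carry signs and are added up before they are estimated.
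\end{abstract}

\maketitle

\section{Introduction}

The random graph $G(n,p)$ conditioned to contain no triangle is a basic object of probabilistic combinatorics. For $p\ll n^{-1/2}$, the probability of the conditioning event is governed by Poisson heuristics \cite{JLR}. For $p\gg n^{-1/2}$, the conditioned graph is close to bipartite \cite{Luc}. The change takes place in the window $p\sim c/\sqrt n$, where Jenssen, Perkins, Potukuchi and Simkin proved that there is a phase transition \cite{JPPS2}.

The natural way to sample this graph is the Glauber dynamics, which resamples one pair of vertices at a time. The same authors showed in \cite{JPPS1} that it mixes in $O(n^2\log n)$ updates when $c<1/\sqrt2$, and that it mixes slowly when $c$ exceeds a large constant. To our knowledge the range in between has remained open. In this paper we prove that there is a single threshold, and that it equals
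\begin{equation}\label{eq:cs}
c_s=\min_{0<\theta<1}\ \frac{\sqrt{2\log(1/\theta)}}{1-\theta}\,\exp\Big(\frac{2\theta\log(1/\theta)}{(1-\theta)^2}\Big)\approx 3.350 .
\end{equation}
Below $c_s$ the dynamics mixes in $\Theta(n^2\log n)$ updates (Theorem \ref{thm:rapid}). Above $c_s$ it needs $e^{\Omega(\sqrt n)}$ updates (Theorem \ref{thm:slow}). We do not treat the point $c=c_s$.

Our starting point is the aggregate path coupling method, introduced by Kovchegov, Otto and Titus \cite{KOT} for the mean-field Blume-Capel model. Classical path coupling \cite{BD} needs every pair of neighboring states to contract. They observed that it is enough to add up the effects of the disagreements first, and to obtain contraction of the total when one state is near equilibrium. This carries rapid mixing up to the point where a metastable state appears. The constant $c_s$ plays the same role here, the metastable state being a nearly bipartite graph.

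Two difficulties are new. First, the order parameter is a function of two variables instead of a number, and we must rule out every nonconstant solution of its equation below $c_s$. Second, under the usual coupling the disagreements multiply even at equilibrium once $c>\sqrt{e/2}$. However, an extra edge in one copy produces extra edges in the \emph{other} copy, so successive generations of disagreements have opposite signs. After a few generations they are spread so evenly that they cancel in the aggregate. We work with gradients of the semigroup, which is the dual form of a coupling, because this keeps track of the signs.

Several ingredients have close precedents. Burn-in arguments and coupling with the stationary distribution go back to \cite{DF,HV}. They were applied to ferromagnetic exponential random graphs in \cite{BBS}, and a burn-in is also used in \cite{JPPS1}. The gradient identity of Section \ref{sec:pc} is the commutation relation behind the Bochner method for birth and death dynamics \cite{BCDP,KKO}. That cancellation can push rapid mixing past the reach of worst-case influence bounds was shown, through spectral gaps, in \cite{CCCYZ,GJMPPS}. The free energy of Section \ref{sec:model}, and its two-block critical points, appear in Zhao's study of lower tails \cite{Zhao}.

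The model and its mean-field equation are analyzed in Section \ref{sec:model}. In Section \ref{sec:glauber} we define the dynamics and show that it follows the mean-field flow. Section \ref{sec:pc} sets up the signed path coupling. Rapid mixing is proved in Section \ref{sec:rapid} and slow mixing in Section \ref{sec:slow}.

\section{Triangle-Free Graphs and the Mean-Field Equation}\label{sec:model}

Fix $c>0$ and let $\lambda=c/\sqrt n$. On the set $\Omega_n$ of triangle-free graphs on $\{1,\dots,n\}$ define
\[
\mu_n(G)=\frac{\lambda^{|G|}}{Z_n(c)},
\]
where $|G|$ is the number of edges. This is $G(n,p)$ conditioned on $\Omega_n$, with $p=\lambda/(1+\lambda)$. Replacing $c$ by a sequence tending to $c$ only adds $o(1)$ terms to the estimates below, so the results hold whenever $p\sqrt n\to c$.

A \emph{kernel} is a bounded measurable function on $[0,1]^2$. We write $(UV)(x,y)=\int U(x,z)V(z,y)\,dz$ for the operator product and $U\odot V$ for the pointwise product. Exponentials are taken pointwise. The $L^2$ norm is $\|\cdot\|_2$ and the operator norm is $\|\cdot\|$, so that $\|U\|\le\|U\|_2$ and $\|UV\|_2\le\|U\|\,\|V\|_2$. Let $\mathcal W$ be the set of symmetric kernels with values in $[0,c]$.

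If edges appear independently with probabilities $W(x,y)/\sqrt n$, then $x$ and $y$ have no common neighbor with probability about $e^{-W^2(x,y)}$. This leads to the \emph{mean-field equation}
\begin{equation}\label{eq:mf}
W=\Gamma(W),\qquad \Gamma(W)=c\,e^{-W^2},\qquad W\in\mathcal W .
\end{equation}
It has exactly one constant solution, the number $q=q(c)$ with $qe^{q^2}=c$.

Next split $[0,1]$ into two halves, and let $W$ equal $a$ within the halves and $b>a$ between them. Then \eqref{eq:mf} reads $a=ce^{-(a^2+b^2)/2}$ and $b=ce^{-ab}$. With $\theta=a/b$ this is equivalent to
\begin{equation}\label{eq:branch}
b=b(\theta):=\frac{\sqrt{2\log(1/\theta)}}{1-\theta},\qquad c=c(\theta):=b(\theta)\,e^{\theta b(\theta)^2}.
\end{equation}
The function $c(\theta)$ tends to infinity at both ends of $(0,1)$, and its minimum is the constant $c_s$ of \eqref{eq:cs}. So these two-block solutions exist exactly when $c\ge c_s$. The next theorem shows that no other nonconstant solution appears earlier.

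\begin{thm}\label{thm:unique}
For $c<c_s$, the only solution of \eqref{eq:mf} is the constant $q$.
\end{thm}

\begin{proof}
Let $W$ be a nonconstant solution. We show that $c\ge c_s$. Since $c(0.015)^2<11.25$, we may assume $c^2\le 11.25$. Put
\[
\beta=(\operatorname{ess\,sup}W)^2,\qquad k=\operatorname{ess\,inf}W^2,\qquad\text{so that}\qquad c^2=\beta e^{2k}.
\]
In this proof all integrals are taken against $\beta$ times Lebesgue measure. Let $H$ be the integral operator with kernel $h=W/\sqrt\beta\in[0,1]$, and let $\mathcal R\subset L^2$ be the essential range of $x\mapsto h(x,\cdot)$. Every $f\in\mathcal R$ satisfies
\begin{equation}\label{eq:row}
0<f\le1,\qquad \log f=k-Hf .
\end{equation}
Since $H$ is compact, so is $\mathcal R$. Hence there are $f,g\in\mathcal R$ with $\int fg=k$.

\smallskip\noindent\emph{Step 1: $f\ne g$.}
Since $W$ is symmetric and nonconstant, $\mathcal R$ contains some $\tilde f\neq f$. Let $s=\int(f-\tilde f)_+$ and $s'=\int(\tilde f-f)_+$. By \eqref{eq:row}, $-s'\le\log(\tilde f/f)\le s$, so $s$ and $s'$ are both positive. Integrating these bounds over $\{f>\tilde f\}$ and over its complement gives
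\[
\int f\ \ge\ \frac{s}{1-e^{-s'}}+\frac{s'}{e^s-1}\ \ge\ \frac s2+\frac s{s'}+\frac{s'}s\Big(1-\frac s2\Big).
\]
If $s\ge3/2$, the middle expression is at least $3/2$. Otherwise the last one is at least $s/2+2\sqrt{1-s/2}\ge7/4$. So $\int f\ge 3/2$. If $f=g$, then $\beta k\ge(\int f)^2\ge9/4$. This gives $c^2\ge\frac94e^{2k}/k\ge\frac92e>11.25$, a contradiction.

\smallskip\noindent\emph{Step 2: a priori bounds.}
Put
\[
P=\int f(1-g),\quad Q=\int g(1-f),\quad Z=\int(1-f)(1-g),\quad V=\int|f-g| .
\]
Then $\beta=k+P+Q+Z$ and $0<V\le P+Q\le\beta-k$. By \eqref{eq:row} and $0\le h\le1$,
\[
\int(f-g)\log\frac fg=-\int(f-g)H(f-g)\le2\int(f-g)_+\int(g-f)_+\le\frac{V^2}2 .
\]
So $\ell=|\log(f/g)|$ has mean at most $V/2$ under the probability density $|f-g|/V$. Where $f\ne g$ we have $\sqrt{fg}=|f-g|/(2\sinh(\ell/2))$, and $1/\sinh$ is convex and decreasing. The Cauchy--Schwarz and Jensen inequalities give
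\begin{equation}\label{eq:sinh}
\sqrt{\beta k}\ \ge\ \int\sqrt{fg}\ \ge\ \frac{V}{2\sinh(V/4)} .
\end{equation}
The right side decreases in $V$. Replacing $V$ by $\beta-k$ and rearranging yields
\begin{equation}\label{eq:rough}
\beta-k\ge2\log(\beta/k).
\end{equation}

Since $\log x\ge2(x-1)/(x+1)$ for $x\ge1$, this implies $\beta+k\ge4$, and so $\beta>2$. Now $\beta\le\bar\beta(k):=11.25\,e^{-2k}$, which gives $k<0.87$. The convex function $\bar\beta(k)+k$ is less than $4$ at $0.6$ and at $0.87$, so $k<0.6$. As $x-2\log x$ increases for $x\ge2$, \eqref{eq:rough} also gives
\[
\psi(k):=\bar\beta(k)-k-2\log(\bar\beta(k)/k)\ge0 .
\]
The function $k\psi'(k)=2+3k-22.5\,ke^{-2k}$ is convex on $[0,1]$ and negative at $1/4$ and at $0.6$. Also $\psi(1/4)<-0.03$. Therefore
\begin{equation}\label{eq:ksmall}
k<1/4 .
\end{equation}
It follows that $\sqrt{\beta k}<1.31<3/\sinh(3/2)$, so $V>6$ by \eqref{eq:sinh}. By symmetry we may assume $Q\ge P$. Then $3<Q\le11.25$.

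\smallskip\noindent\emph{Step 3: pointwise bounds.}
Let $\bar H$ be the operator with the nonnegative kernel $1-h$. By \eqref{eq:row},
\[
\bar Hf=P+\log f,\qquad \bar Hg=Q+\log g .
\]
In particular $f\ge e^{-P}$. Hence $k\ge e^{-P}(Q+k)$, and so $e^P>1+4Q$. The concave function $\log(1+4Q)-Q/8$ exceeds $\log 8$ at $Q=3$ and at $Q=11.25$. Thus $P-Q/8>\log8$, and clearly $Q-P/8>\log 8$ as well. Consequently the equations
\begin{equation}\label{eq:sigma}
\log(1/\sigma)=Q-\sigma P,\qquad \log(1/\sigma')=P-\sigma'Q
\end{equation}
have smallest positive roots $\sigma,\sigma'<1/8$.

Let $\sigma_1=\operatorname{ess\,inf}g/f>0$. Then $\bar Hg\ge\sigma_1\bar Hf$. If $\sigma_1\le 1$, this gives $\log(g/f)\ge\sigma_1P-Q$, hence $\log(1/\sigma_1)\le Q-\sigma_1P$. So in all cases $\sigma_1\ge\sigma$. Therefore $\bar Hg\ge\sigma\bar Hf$. Together with the symmetric argument, this says
\begin{equation}\label{eq:pointwise}
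g\ge\sigma f^{\sigma},\qquad f\ge\sigma'g^{\sigma'} .
\end{equation}

\smallskip\noindent\emph{Step 4: reduction to two blocks.}
Let $\alpha=\sigma/(1-\sigma)$ and $\alpha'=\sigma'/(1-\sigma')$, both less than $1/7$. We claim that, pointwise,
\begin{equation}\label{eq:lp}
\alpha f(1-g)+\alpha'g(1-f)\le fg+\tfrac2{49}(1-f)(1-g).
\end{equation}
If $f=1$ or $g=1$, this is immediate from \eqref{eq:pointwise}. Otherwise put $x=f/(1-f)$ and $y=g/(1-g)$. The claim becomes $(x-\alpha')(\alpha-y)+\alpha\alpha'\le2/49$. If $x>\alpha'$ and $y<\alpha$, then \eqref{eq:pointwise} gives
\[
\alpha-y\le\frac{\sigma-g}{(1-\sigma)^2}\le\alpha^2\log\frac1f\le\frac{\alpha^2}{x},
\]
so $(x-\alpha')(\alpha-y)\le\alpha^2$. The case $x<\alpha'$, $y>\alpha$ is symmetric, and in the remaining cases the product is not positive. This proves \eqref{eq:lp}.

Set $k_0=\alpha P+\alpha'Q$ and $\beta_0=k_0+P+Q$. Integrating \eqref{eq:lp} gives $k_0\le k+2Z/49$. If $k\ge k_0$, then $\beta\ge\beta_0$. If $k<k_0$, then $\beta-\beta_0\ge23.5\,(k_0-k)\ge2\beta(k_0-k)$, so $\log(\beta/\beta_0)\ge2(k_0-k)$. In both cases
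\begin{equation}\label{eq:reduce}
c^2\ge\beta_0e^{2k_0}.
\end{equation}
Since $\beta_0>6$, this also shows $k_0<1/3$.

\smallskip\noindent\emph{Step 5: equal blocks are extremal.}
Put $A=P/(1-\sigma)$, $A'=Q/(1-\sigma')$, $B=\sigma A$ and $B'=\sigma'A'$. Then $\beta_0=A+A'$ and $k_0=B+B'$. Let
\[
\theta=k_0/\beta_0,\qquad \xi=(A-A')/\beta_0,\qquad \zeta=(B-B')/k_0 .
\]
By \eqref{eq:sigma}, $A\log(A/B)=A(A'-B')-B(A-B)$, and similarly with primes exchanged. Adding the two identities gives
\[
A\log\frac AB+A'\log\frac{A'}{B'}=\frac12\Big[(\beta_0-k_0)^2-\beta_0^2\xi^2+k_0^2\zeta^2\Big].
\]
By Pinsker's inequality the left side is at least $\beta_0\log(1/\theta)+\beta_0(\xi-\zeta)^2/2$. Moreover
\[
k_0^2\zeta^2\le2k_0^2\xi^2+2k_0^2(\xi-\zeta)^2\le\beta_0^2\xi^2+\beta_0(\xi-\zeta)^2 .
\]
Hence $2\log(1/\theta)\le\beta_0(1-\theta)^2$, that is, $\beta_0\ge b(\theta)^2$. By \eqref{eq:reduce}, $c\ge c(\theta)\ge c_s$.
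\end{proof}

The dynamics will be approximated by the \emph{mean-field flow}
\begin{equation}\label{eq:flow}
\dot W_t=\Gamma(W_t)-W_t,
\end{equation}
which preserves $\mathcal W$. Note that for $W,W'\in\mathcal W$,
\begin{equation}\label{eq:lip}
\|\Gamma(W)-\Gamma(W')\|_2\le2c^2\|W-W'\| .
\end{equation}
The next two lemmas describe the flow on either side of $c_s$.

\begin{lemma}\label{lem:attract}
Let $c<c_s$ and $\ve>0$. There is $S$ such that every solution of \eqref{eq:flow} in $\mathcal W$ satisfies $\|W_t-q\|_2\le\ve$ for $t\ge S$.
\end{lemma}

\begin{proof}
Suppose $\|W_j-\Gamma(W_j)\|_2\to0$. By the compactness theorem for graphons \cite[Theorem 9.23]{Lov}, a subsequence converges in cut norm to some $W\in\mathcal W$, after measure-preserving relabelings. For uniformly bounded symmetric kernels,
\begin{equation}\label{eq:cut}
\|U\|\le C\|U\|_\square^{1/4},
\end{equation}
where $\|\cdot\|_\square$ is the cut norm \cite[Lemma 8.12]{Lov}. By \eqref{eq:lip}, $W_j\to\Gamma(W)$ in $L^2$. So $W=\Gamma(W)$, and $W=q$ by Theorem \ref{thm:unique}. Thus $W$ is close to $q$ in $L^2$ whenever $\|W-\Gamma(W)\|_2$ is small.

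The free energy
\[
\Psi(W)=\iint\Big(W\log\frac Wc-W\Big)+\frac13\iint W\odot W^2
\]
is bounded and uniformly $L^2$-continuous on $\mathcal W$. Along the flow,
\[
\frac{d}{dt}\Psi(W_t)=-\iint\big(W_t-\Gamma(W_t)\big)\log\frac{W_t}{\Gamma(W_t)}\le-\frac1c\|\dot W_t\|_2^2 .
\]
So for every $\delta>0$ there is a time $s\le C/\delta^2$ with $\|\dot W_s\|_2\le\delta$, and then $W_s$ is close to $q$. It follows that $\inf\Psi=\Psi(q)$. It also follows that $\int_s^\infty\|\dot W_t\|_2^2\,dt\le\omega(\delta)$, where $\omega(\delta)\to0$ as $\delta\to0$, uniformly in $W_0$. For any $t\ge s$ we can therefore find $t'\in[t,t+1]$ such that $\|\dot W_{t'}\|_2^2$ and $\|W_t-W_{t'}\|_2^2$ are both at most $\omega(\delta)$. Taking $\delta$ small proves the lemma.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $c>c_s$. There is a two-block solution $W_*$ of \eqref{eq:mf}, with values $a<b$, that has the following properties.

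{\em (a)} For some $\kappa>0$, every $x$ and every $\varphi\in L^2[0,1]$,
\[
\int\frac{\varphi(y)^2}{W_*(x,y)}\,dy+2\langle\varphi,W_*\varphi\rangle\ \ge\ \kappa\int\frac{\varphi(y)^2}{W_*(x,y)}\,dy .
\]

{\em (b)} The flow started from the two-block kernel with values $(0,b_0)$, where $b\le b_0\le c$, converges to $W_*$.
\end{lemma}

\begin{proof}
Along the branch \eqref{eq:branch} write $L=\log(1/\theta)$, $\beta=b(\theta)^2$ and $k=\theta\beta=ab$. Let $\theta_s$ minimize $c(\theta)$. The function $k=L/(2\sinh^2(L/2))$ increases with $\theta$ and lies in $(1/4,1/3)$ at $\theta=1/20$. Applying \eqref{eq:ksmall} to the two-block solution at $c=c_s$, we get $\theta_s<1/20$.

Let $\partial=\theta\,d/d\theta$. Differentiation gives $\partial\log\beta=-1/L+2\theta/(1-\theta)$ and
\[
\beta(1-\theta)^2\,\partial\log c(\theta)=k\beta-(1+k)(1+k\theta).
\]
On $(0,1/20]$ we have $-1/L<\partial\log\beta<0$, so
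\[
\partial\log\frac{k\beta}{(1+k)(1+k\theta)}\ \ge\ 1-\frac2L-\frac k{1+k}-2k\theta\ >\ 0.33-\frac14-\frac1{30}>0 .
\]
This ratio equals $1$ at $\theta_s$, so it is less than $1$ on $(0,\theta_s)$, and $c(\theta)$ strictly decreases there. Let $W_*$ correspond to the unique $\theta<\theta_s$ with $c(\theta)=c$. In terms of $a$ and $b$ we have shown that
\begin{equation}\label{eq:stab}
ab^3<(1+a^2)(1+ab).
\end{equation}

Let $\varphi_1$ be the mean of $\varphi$ on the block containing $x$, and $\varphi_2$ its mean on the other block. In (a), the left side minus the right side is at least
\[
\frac12\Big[\Big(\frac{1-\kappa}a+a\Big)\varphi_1^2+2b\varphi_1\varphi_2+\Big(\frac{1-\kappa}b+a\Big)\varphi_2^2\Big].
\]
By \eqref{eq:stab} this is nonnegative for small $\kappa$.

On two-block kernels the flow is $\dot a_t=ce^{-(a_t^2+b_t^2)/2}-a_t$ and $\dot b_t=ce^{-a_tb_t}-b_t$. Each right side is nonincreasing in the other variable. So the flow preserves the partial order in which a larger element has smaller first and larger second coordinate. The point $(0,c)$ is the largest element of $[0,c]^2$. Its trajectory is therefore monotone and converges to a fixed point above $(a,b)$. That fixed point has ratio at most $\theta$, so it equals $(a,b)$. The trajectory in (b) lies between this one and $(a,b)$.
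\end{proof}

\section{Glauber Dynamics and Mixing Times}\label{sec:glauber}

A pair $e$ is \emph{open} in $G\in\Omega_n$ if $e\notin G$ and $G+e\in\Omega_n$. Every pair has a death clock of rate $1$ and a birth clock of rate $\lambda$, all independent. When the death clock rings, the edge is removed if it is present. When the birth clock rings, the edge is added if the pair is open. This is the heat-bath Glauber dynamics $(G_t)$ for $\mu_n$, run in continuous time. One unit of time corresponds to about $n^2/2$ updates. We denote the generator by $\mathcal L$ and the semigroup by $P_t$, and set
\[
\tmix=\inf\Big\{t:\ \max_{G\in\Omega_n}\|P_t(G,\cdot)-\mu_n\|_{TV}\le\tfrac14\Big\}.
\]

We say that a statement holds \emph{persistently for $t\ge t_1$} if there is $\gamma>0$ such that, for all large $n$, with probability at least $1-e^{-\gamma\sqrt n}$ it holds for all $t\in[t_1,e^{\gamma\sqrt n}]$. This is always uniform over the initial graphs under consideration. The letter $C$ denotes constants depending only on $c$. For matrices and vectors, $|\cdot|_1$ is the sum of the absolute values of the entries, $|\cdot|_2$ is the Euclidean norm and $|\cdot|_\op$ is the spectral norm. The all-ones matrix is $J$, and $\mathbf e_x$ is a coordinate vector.

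Let $\hat G_t$ consist of the pairs whose last ring in $(0,t]$ was a birth. Every edge of $G_t$ lies in $\hat G_t$, or lies in $G_0$ and has had no ring. Let $\mathcal S$ be the set of triangle-free graphs contained in some graph of maximum degree at most $2c\sqrt n$ whose adjacency matrix $B$ satisfies $|B-\lambda J|_\op\le(4\sqrt c+2)n^{1/4}$. This set is closed under deleting edges. Put $\Delta=6c\sqrt n$.

\begin{lemma}\label{lem:sparse}
{\em (a)} From any initial graph, $G_{3\log n}\in\mathcal S$ with probability $1-o(1)$. In particular $\mu_n(\mathcal S)=1-o(1)$.

{\em (b)} If $G_0$ has maximum degree at most $2c\sqrt n$, then persistently for $t\ge0$ the graph $G_0\cup\hat G_t$ has maximum degree at most $\Delta$.

{\em (c)} For every $T$ there is $K$ with the following property. If $G_0\in\mathcal S$ and $s\ge0$, then with probability $1-e^{-\Omega(\sqrt n)}$ the adjacency matrix $U$ of $\bigcup_{s\le t\le s+T}G_t$ satisfies $\max_x|U^2\mathbf e_x|_2\le K\sqrt n$.
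\end{lemma}

\begin{proof}
A symmetric matrix with independent centered entries bounded by $1$, whose variances sum to at most $\sigma^2$ in each row, has norm greater than $4\sigma+x$ with probability at most $ne^{-\Omega(x^2)}$ \cite[Corollary 3.12 and Remark 3.13]{BvH}. Combine this with Chernoff's bound. For fixed $L$, with probability $1-e^{-\Omega(\sqrt n)}$, the graph $G(n,L/\sqrt n)$ has maximum degree at most $2L\sqrt n$, and its adjacency matrix is within $(4\sqrt L+2)n^{1/4}$ of $LJ/\sqrt n$ in spectral norm.

The union of the $\hat G_t$ over a time interval of length $T$ is stochastically contained in $G(n,(1+T)\lambda)$. With $T=0$ this gives (a), because every pair has had a ring by time $3\log n$ with probability $1-o(1)$. With $T=1$ and a union bound it gives (b).

In (c), $U$ is entrywise at most a sum $B$ of two adjacency matrices of the above kind. Thus $B=O(n^{-1/2})J+B'$ with $|B'|_\op=O(n^{1/4})$, while $|B\mathbf e_x|_1=O(\sqrt n)$ and $|B\mathbf e_x|_2=O(n^{1/4})$. Hence $|B^2\mathbf e_x|_2=O(\sqrt n)$.
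\end{proof}

For Section \ref{sec:slow} we allow a small variant of the dynamics. Fix a partition of the vertices into sets $V_1,V_2$ whose sizes differ by at most one, and a time $t_0\ge0$. Before time $t_0$, births inside $V_1$ and inside $V_2$ are suppressed. Let $\chi_t$ be the indicator of $(V_1\times V_2)\cup(V_2\times V_1)$ for $t<t_0$, and let $\chi_t\equiv1$ for $t\ge t_0$. The Glauber dynamics itself is the case $t_0=0$.

Let $A_t$ be the adjacency matrix of $G_t$, and let $O_t$ be the $0/1$ matrix of the pairs that can be added at time $t$. In the rest of this section and in Section \ref{sec:slow}, we regard $n\times n$ matrices as step kernels and multiply them as kernels. Define
\[
Y_t=\sqrt n\,A_t,\qquad w_t=c\int_0^te^{-(t-s)}O_s\,ds\ \in\mathcal W .
\]

\begin{lemma}\label{lem:hydro}
For every $\ve>0$ there is $t_\ve$ such that, whenever $G_0$ has maximum degree at most $2c\sqrt n$, persistently for $t\ge t_\ve$,
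\[
\text{\em (a)}\quad\|Y_t-w_t\|\le\ve,\qquad\qquad \text{\em (b)}\quad\|O_t-\chi_t\odot e^{-w_t^2}\|\le\ve .
\]
If $G_0$ is empty, these hold persistently for $t\ge0$, and so does
\[
\text{\em (c)}\quad\Big|\frac1{|V_i|}\sum_{v\in V_i}\big(O_t(u,v)e^{w_t^2(u,v)}-\chi_t(u,v)\big)\Big|\le\ve\quad\text{for all $u$ and $i=1,2$}.
\]
\end{lemma}

\begin{proof}
We use Freedman's inequality in the matrix form of \cite{Tr}, which passes to continuous time by discretization. Suppose a martingale of symmetric $d\times d$ matrices has jumps of norm at most $\rho$ and predictable quadratic variation of norm at most $\sigma^2$. Then its increment has norm greater than $x$ with probability at most $2d\exp(-x^2/(2\sigma^2+2\rho x/3))$.

All martingales are stopped when the degree bound of Lemma \ref{lem:sparse}(b) fails. Until then the chain jumps at rate $O(n^{3/2})$, and a jump changes $O(\sqrt n)$ entries of $O_t$. Let $\eta>0$ be small in terms of $\ve$. It is enough to prove each estimate below at a fixed time, with failure probability $e^{-\Omega(\sqrt n)}$. Indeed, take a time grid of mesh $n^{-2}$ containing $t_0$. Persistently, each grid interval contains at most $\eta\sqrt n$ jumps, and these change each quantity that we estimate by at most $C\eta$.

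\smallskip\noindent\emph{The graph.}
The process $M_t=A_t-A_0-\int_0^t(\lambda O_s-A_s)\,ds$ is a martingale, and
\[
R_t:=Y_t-w_t=e^{-t}Y_0+\sqrt n\int_0^te^{-(t-s)}\,dM_s .
\]
In the spectral norm the jumps of $M$ have size $1$, and its quadratic variation grows at rate at most $\lambda n+\Delta$. Freedman's inequality with $x=\eta\sqrt n$ shows that, persistently for $t\ge 0$,
\begin{equation}\label{eq:R}
\|R_t\|\le C\eta+e^{-t}\|Y_0\| .
\end{equation}
Since $\|Y_0\|\le2c$, this proves (a).

\smallskip\noindent\emph{The open pairs.}
For $x\ne y$ let $X_s(x,y)$ be the number of common neighbors of $x$ and $y$. It decreases by one at rate $2X_s(x,y)$. It increases by one at rate $D_s(x,y)$, where $D_s=c(Y_sO_s+O_sY_s)\le12c^2$. Fix $t$. A direct computation shows that
\[
N_s(x,y)=\big(1-e^{-2(t-s)}\big)^{X_s(x,y)}\exp\Big(\int_0^se^{-2(t-r)}D_r(x,y)\,dr\Big),\qquad 0\le s\le t,
\]
is a bounded martingale. Its jumps are at most $Ce^{-2(t-s)}$. Its endpoints satisfy
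\[
0\le 1-N_0\le e^{-2t}X_0,\qquad N_t=\one\{X_t=0\}\,e^{\hat K_t},\quad\text{where }\hat K_t=\int_0^te^{-2(t-s)}D_s\,ds .
\]
Put $N_s(x,x)=1$.

The sum of $N_s$ over a fixed product set has jumps $O(\sqrt n)$ and quadratic variation $O(n^{5/2})$. So it moves by more than $\eta n^2$ with probability $e^{-\Omega(n^{3/2})}$. A union bound over the $4^n$ product sets gives $\|N_t-N_0\|_\square\le\eta$. The mean of the entries of $X_0$ is at most $4c^2$. By \eqref{eq:cut}, $\|N_t-1\|$ is therefore small when $\eta$ is small and either $t$ is large or $G_0$ is empty.

Since $\frac d{dt}w_t^2=-2w_t^2+c(w_tO_t+O_tw_t)$, we have
\begin{equation}\label{eq:K}
\hat K_t-w_t^2=c\int_0^te^{-2(t-s)}(R_sO_s+O_sR_s)\,ds .
\end{equation}
By \eqref{eq:R} this is small in $L^2$ under the same conditions. Hence $\one\{X_t=0\}e^{w_t^2}-1$ is small in operator norm.

The kernel $w_t^2$ is the Gram kernel of vectors of length at most $c$. So pointwise multiplication by it has norm at most $c^2$ with respect to the operator norm. By the exponential series, pointwise multiplication by $e^{-w_t^2}$ has norm at most $e^{c^2}$. Multiplication by $\chi_t$ has norm at most $1$. Finally, $O_t$ and $\chi_t\one\{X_t=0\}$ differ in at most $\Delta+1$ entries of each row. This proves (b).

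\smallskip\noindent\emph{A single row.}
Let $G_0$ be empty and fix $u$. Consider the martingale $\sum_{v\in V_i}N_s(u,v)$. Pairs containing $u$ jump at total rate $O(\sqrt n)$ and change it by $O(\sqrt n)$. Any other pair affects it only if it contains a neighbor of $u$. Such pairs jump at total rate $O(n)$ and change it by $O(1)$. So the sum ends within $\eta n$ of $|V_i|$, except with probability $e^{-\Omega(\sqrt n)}$.

It remains to show that row $u$ of \eqref{eq:K} is small in $L^1$. Row $u$ of $O_sR_s$ has $L^2$ norm at most $\|R_s\|$. So it suffices to prove that $\|(R_tO_t)(u,\cdot)\|_{L^1}\le C\eta$ at a fixed time $t$.

Let $t'=\max(0,t-\log(1/\eta))$ and write
\[
R_t(u,\cdot)=e^{-(t-t')}R_{t'}(u,\cdot)+R^*,\qquad R^*=\sqrt n\int_{t'}^te^{-(t-s)}\,dM_s(u,\cdot).
\]
The first term has $L^1$ norm at most $C\eta$. From time $t'$ on, run a second process $G'$ with the same clocks on the vertices other than $u$, starting from $G_{t'}$ with $u$ deleted. Let $O'_t$ be its matrix of addable pairs, extended by zero. It is determined by $G_{t'}$ and the clocks of the pairs not containing $u$. Conditionally on these, $M(u,\cdot)$ is still a martingale. So for each $v$, the quantity $\int R^*(z)O'_t(z,v)\,dz$ is the increment of a martingale with jumps and quadratic variation $O(n^{-1/2})$. With probability $1-e^{-\Omega(\sqrt n)}$, all these quantities are at most $\eta$ in absolute value.

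The number $\nu$ of edges on which $G$ and $G'$ differ is at most $\Delta$ at time $t'$. It increases by one at rate at most $\lambda n+2\lambda\Delta\nu$. It is thus dominated by a linear birth process of bounded rate with immigration at rate $O(\sqrt n)$, run for a bounded time. Family sizes in this process are geometric, so $\nu\le n^{3/4}$ with probability $1-e^{-\Omega(\sqrt n)}$. Then $O_t$ and $O'_t$ differ in $O(n^{5/4})$ entries. Since $|R^*|=O(\sqrt n)$, replacing $O_t'$ by $O_t$ costs $O(n^{-1/4})$ in $L^1$. This proves (c).
\end{proof}

\section{Path Coupling}\label{sec:pc}

In this section and the next, $t_0=0$ and products of matrices are ordinary matrix products. The matrix $D_t$ above is then $D_t=\lambda(A_tO_t+O_tA_t)$.

Given $\phi:\Omega_n\to[0,1]$, define
\[
F_t(G,e)=P_t\phi(G+e)-P_t\phi(G)
\]
if $e$ is open in $G$, and $F_t(G,e)=0$ otherwise. Path coupling amounts to bounding $F_t$. We express it through a matrix $m_t$ of \emph{signed disagreements}, carried along a single trajectory $(G_t)$.

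Let $uv$ be open in $G_0$, and set $m_0=\mathbf e_u\mathbf e_v^{\mathsf T}$. Between the jumps of the chain, $m_t$ solves
\begin{equation}\label{eq:m}
\dot m=D\odot m-m-\lambda\,O\odot(Am+mA).
\end{equation}
At a jump, the entries whose pairs are no longer open are set to zero.

\begin{lemma}\label{lem:rep}
For every $t_*$, the process $\sum_{x,y}m_t(x,y)F_{t_*-t}(G_t,xy)$, $0\le t\le t_*$, is a martingale.
\end{lemma}

\begin{proof}
For distinct open pairs, write $e\sim e'$ if $G+e+e'$ contains a triangle. If $e=xy$, these $e'$ are the open pairs $zy$ with $xz\in G$ and the open pairs $xz$ with $zy\in G$. Their number is $D(e)/\lambda$.

For open $e$, subtract $\mathcal LP_t\phi(G)$ from $\mathcal LP_t\phi(G+e)$ and match the transitions. The unmatched ones are the death of $e$ from $G+e$, and the births from $G$ of $e$ and of the pairs $e'\sim e$. This gives
\begin{align*}
\partial_tF_t(G,e)={}&\sum_{e'\in G}\big[F_t(G-e',e)-F_t(G,e)\big]+\lambda\sum_{e'\text{ open in }G+e}\big[F_t(G+e',e)-F_t(G,e)\big]\\
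&-(1+\lambda)F_t(G,e)-\lambda\sum_{e'\sim e}F_t(G,e').
\end{align*}
Since $F_t(G+e',e)=0$ when $e'=e$ or $e'\sim e$, we can rewrite this as
\[
\partial_tF_t(G,e)=\mathcal L[F_t(\cdot,e)](G)+(D(e)-1)F_t(G,e)-\lambda\sum_{e'\sim e}F_t(G,e').
\]
Equation \eqref{eq:m} is the adjoint of the last two terms. An entry of $m$ is erased only when the corresponding value of $F$ becomes zero. So the drift of the sum vanishes.
\end{proof}

While the degrees are at most $\Delta$, equation \eqref{eq:m} gives the pathwise bound
\begin{equation}\label{eq:growth}
|m_t|_1\le e^{Ct}.
\end{equation}
An entry $m(e)$ is erased at rate $D(e)+\lambda$, which compensates the term $D\odot m$. Thus
\begin{equation}\label{eq:sde}
dm=\big[-(1+\lambda)m-\lambda\,O\odot(Am+mA)\big]dt+d(\text{martingale}).
\end{equation}

Estimating the right side of \eqref{eq:sde} by absolute values is classical path coupling. It gives contraction when $D<1$, and the degree bound $c\sqrt n$ turns this into the condition $2c^2<1$ of \cite{JPPS1}. Even the equilibrium value $D\approx2q^2$ exceeds $1$ once $c>\sqrt{e/2}$. To reach $c_s$ we must use the sign of the second term.

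\section{Rapid Mixing Below the Metastable Critical Value}\label{sec:rapid}

We first show that for $c<c_s$ the chain soon enters a neighborhood of the constant kernel and stays there. We then prove contraction in the aggregate inside this neighborhood.

\begin{lemma}\label{lem:burn}
Let $c<c_s$ and $\ve>0$. There is $T_0$ such that, for $G_0\in\mathcal S$, persistently for $t\ge T_0$,
\begin{equation}\label{eq:near}
\big|A_t-qJ/\sqrt n\big|_\op\le\ve\sqrt n .
\end{equation}
\end{lemma}

\begin{proof}
In kernel notation, \eqref{eq:near} says $\|Y_t-q\|\le\ve$. Take $S$ from Lemma \ref{lem:attract} with $\ve/2$ in place of $\ve$. Apply Lemma \ref{lem:hydro} with a tolerance $\ve'$, and let $t\ge T_0:=t_{\ve'}+S$. On $[t-S,t]$ we have $\|\dot w-\Gamma(w)+w\|\le c\ve'$. By \eqref{eq:lip} and Gronwall's inequality, $w_t$ is within $Ce^{CS}\ve'$ of the flow started from $w_{t-S}$, in operator norm. Hence $\|Y_t-q\|\le\ve'+Ce^{CS}\ve'+\ve/2$. This is at most $\ve$ for small $\ve'$.
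\end{proof}

\begin{lemma}\label{lem:aggregate}
There is $T=T(c)$ such that for every $K$ there is $\ve>0$ with the following property. Let $\tau$ be the first time $t$ at which one of these conditions fails:
\begin{enumerate}
\item[(i)] $G_t$ has maximum degree at most $\Delta$;
\item[(ii)] the bound \eqref{eq:near} holds;
\item[(iii)] the adjacency matrix $U_t$ of $\bigcup_{s\le t}G_s$ satisfies $\max_x|U_t^2\mathbf e_x|_2\le K\sqrt n$.
\end{enumerate}
Then for all large $n$, every $G_0$ and every open pair $uv$,
\[
\E\big[\,|m_T|_1;\ \tau>T\,\big]\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
Constants $C$ do not depend on $T$, $K$ or $\ve$. Constants $C_T$ may depend on $T$ and $K$, but not on $\ve$. Throughout, $t\le T$ and $t<\tau$.

\smallskip\noindent\emph{Layers.}
We sort the disagreements by how many times each endpoint has moved, counting up to two. Write $m=\sum_{i,j\in\{0,1,2\}}m^{ij}$. Here $m^{00}_0=m_0$, the other layers start from zero, and all layers are erased in the same way as $m$. Between jumps,
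\[
\dot m^{ij}=D\odot m^{ij}-m^{ij}-\lambda\,O\odot\big(Am^{i-1,j}+m^{i,j-1}A+\one_{\{i=2\}}Am^{ij}+\one_{\{j=2\}}m^{ij}A\big),
\]
where a layer with a negative index is zero.

Let $U$ be the last value of $U_t$ with $t\le T$ and $t<\tau$. Replacing $A$ by $U$ and all signs by plus gives the entrywise bound
\[
|m^{ij}_t(x,y)|\le C_T\,\pi^i_u(x)\,\pi^j_v(y),
\]
where
\[
\pi^0_u=\mathbf e_u,\qquad\pi^1_u=T\lambda U\mathbf e_u,\qquad\pi_u^2=\sum_{l\ge2}\frac{(T\lambda U)^l}{l!}\,\mathbf e_u .
\]
By (iii), the degrees $U^2(x,x)$ are at most $K\sqrt n$, and $|(\lambda U)^2\mathbf e_u|_2\le c^2Kn^{-1/2}$. Therefore $|\pi^i_u|_1\le C_T$ and $|\pi^2_u|_2\le C_Tn^{-1/2}$. In particular the rows of the layers with $j=2$ are spread out:
\begin{equation}\label{eq:spread}
|m^{i2}_t(x,\cdot)|_2\le C_Tn^{-1/2}\pi^i_u(x).
\end{equation}
The same holds for the columns of the layers with $i=2$.

\smallskip\noindent\emph{Aggregation.}
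Fix a layer $(i,j)$. Let $r$ be its vector of row sums if $j=2$, and let $r=0$ otherwise. Let $s$ be its vector of column sums if $i=2$, and let $s=0$ otherwise. By (ii), $\lambda A=(cq/n)J+E$ with $|E|_\op\le c\ve$. By \eqref{eq:spread},
\[
|m^{i2}E|_1\le\sum_x\sqrt n\,c\ve\,|m^{i2}(x,\cdot)|_2\le C_T\ve ,
\]
and likewise $|Em^{2j}|_1\le C_T\ve$. So the analogue of \eqref{eq:sde} for this layer is
\begin{equation}\label{eq:layer}
dm^{ij}(x,y)=\Big[-(1+\lambda)m^{ij}(x,y)-\frac{cq}n\,O(x,y)\big(r(x)+s(y)\big)+\Phi(x,y)\Big]dt+dM(x,y).
\end{equation}
Here $M$ is the compensated erasure martingale of the layer. By (i), the remainder satisfies
\begin{equation}\label{eq:Phi}
|\Phi|_1\le C\big(|m^{i-1,j}|_1+|m^{i,j-1}|_1\big)+C_T\ve .
\end{equation}

\smallskip\noindent\emph{The noise in the sums is negligible.}
Let $j=2$, let $\varphi=|m^{i2}(x,\cdot)|$ entrywise, and consider the row sum $M^r(x)=\sum_yM(x,y)$. The birth of an edge $xz$ changes it by at most $((A+I)\varphi)(z)$. The birth of an edge $yz$ not containing $x$ changes it by at most $A(x,z)\varphi(y)+A(x,y)\varphi(z)$. Deaths do not change it. So its predictable quadratic variation grows at rate at most
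\[
\lambda\big((\Delta+1)^2+4\Delta\big)|\varphi|_2^2\le C_Tn^{-1/2}\pi^i_u(x)^2 .
\]
Lenglart's inequality $\E\sup|M|\le3\,\E\langle M\rangle^{1/2}$ \cite{Len} now gives
\[
\E\sum_x\sup_t|M^r_t(x)|\le C_Tn^{-1/4}.
\]
When $i=2$, the same bound holds for the column sums $M^s$.

\smallskip\noindent\emph{The sums contract.}
Summing \eqref{eq:layer} over $y$ when $j=2$, and over $x$ when $i=2$, gives a linear system for $(r,s)$, started from zero. The contribution of the second term of \eqref{eq:layer} to the derivative of $|r|_1+|s|_1$ is
\[
-\frac{cq}n\sum_{x,y}O(x,y)\big(\operatorname{sgn}r(x)+\operatorname{sgn}s(y)\big)\big(r(x)+s(y)\big)\le0 .
\]
This is where the signs are used. The pair $(r-M^r,s-M^s)$ is absolutely continuous. It solves the same system with $\Phi$ retained and the noise replaced by a forcing of size at most $C(|M^r|_1+|M^s|_1)$. Consequently
\begin{equation}\label{eq:sums}
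\E\big[|r_t|_1+|s_t|_1;\,t<\tau\big]\le2\int_0^te^{-(t-t')}\,\E\big[|\Phi_{t'}|_1;\,t'<\tau\big]\,dt'+C_Tn^{-1/4}.
\end{equation}

\smallskip\noindent\emph{Conclusion.}
Let $N_{ij}(t)=\E[|m^{ij}_t|_1;\,t<\tau]$. Erasure compensates the growth term for the absolute values of the entries as well. So the drift of $|m^{ij}|_1$ is at most $-|m^{ij}|_1+cq(|r|_1+|s|_1)+|\Phi|_1$. This gives $N_{00}(t)\le e^{-t}$. For the other layers, \eqref{eq:Phi} and \eqref{eq:sums} give
\[
N_{ij}(t)\le C\int_0^t(1+t-t')e^{-(t-t')}\big(N_{i-1,j}+N_{i,j-1}\big)(t')\,dt'+C_T(\ve+n^{-1/4}).
\]
By induction on $i+j\le4$,
\[
\E\big[|m_T|_1;\,\tau>T\big]\le C(1+T)^8e^{-T}+C_T(\ve+n^{-1/4}).
\]
Choose $T$ so that the first term is at most $1/4$. Then take $\ve$ small and $n$ large.
\end{proof}

\begin{thm}\label{thm:rapid}
For $c<c_s$, the Glauber dynamics for $\mu_n$ satisfies $\tmix=\Theta(\log n)$, which corresponds to $\Theta(n^2\log n)$ updates.
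\end{thm}

\begin{proof}
Choose the constants in this order: $T$ from Lemma \ref{lem:aggregate}, $K$ from Lemma \ref{lem:sparse}(c), $\ve$ from Lemma \ref{lem:aggregate}, and $T_0$ from Lemma \ref{lem:burn}. Let $N=\lceil3\log_2n\rceil$ and $t_*=T_0+NT$, and divide $[T_0,t_*]$ into $N$ windows of length $T$.

Start from $G_0\in\mathcal S$ with an open pair $e$. Let $\tau_*$ be the first time at which (i) fails, or at which (ii) or (iii) fails within a window. In (iii) the union is taken from the beginning of the current window. By Lemmas \ref{lem:sparse} and \ref{lem:burn}, $\Prob(\tau_*\le t_*)\le e^{-\Omega(\sqrt n)}$.

Along a given trajectory, $m_t$ depends linearly on its value at the beginning of a window. By the Markov property and Lemma \ref{lem:aggregate}, each window at least halves $\E[|m_t|_1;\,t<\tau_*]$. Now stop the martingale of Lemma \ref{lem:rep} at $\tau_*\wedge t_*$, and use $|F|\le1$ and \eqref{eq:growth}. We obtain
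\[
|F_{t_*}(G_0,e)|\le e^{CT_0}2^{-N}+e^{Ct_*}e^{-\Omega(\sqrt n)}=O(n^{-3}).
\]

Any two graphs of $\mathcal S$ are joined within $\mathcal S$, through the empty graph, by at most $n^2$ single-edge changes. Sum the last bound along this path and take the supremum over $\phi$. This gives
\[
\|P_{t_*}(G,\cdot)-P_{t_*}(G',\cdot)\|_{TV}=O(1/n)\qquad\text{for all } G,G'\in\mathcal S .
\]
By Lemma \ref{lem:sparse}(a), $\tmix\le3\log n+t_*=O(\log n)$.

For the lower bound, start from a balanced complete bipartite graph. At time $\frac14\log n$, with high probability, order $n^{7/4}$ of its edges survive. Graphs in $\mathcal S$ have at most $cn^{3/2}$ edges, so the chain has not yet mixed.
\end{proof}

The proof also determines the probability of being triangle-free in this range. The formula below is due to \cite{JPPS2}, where it is proved for small $c$ and shown to fail for large $c$.

\begin{cor}\label{cor:rate}
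If $0<c\le c_s$ and $p\sqrt n\to c$, then
\[
\lim_{n\to\infty}n^{-3/2}\log\Prob\big(G(n,p)\text{ is triangle-free}\big)=\frac q2+\frac{q^3}3-\frac c2 .
\]
\end{cor}

\begin{proof}
The measure $\mu_n$ is stochastically dominated by $G(n,p)$. Apply Lemma \ref{lem:burn} to the stationary chain at a parameter $x<c_s$. It shows that the mean number of edges, which is $x\,\partial_x\log Z_n(x)$, equals $(q(x)/2+o(1))n^{3/2}$. This mean is at most $xn^{3/2}/2$ for every $x$. By dominated convergence,
\[
n^{-3/2}\log Z_n(c)\to\int_0^c\frac{q(x)}{2x}\,dx=\frac q2+\frac{q^3}3 .
\]
The probability in question is $(1-p)^{\binom n2}$ times the partition function.
\end{proof}

\section{Slow Mixing}\label{sec:slow}

Let $c>c_s$, and let $W_*$ be the kernel of Lemma \ref{lem:stable}, with blocks $V_1$ and $V_2$. We write as if $n$ were even. For odd $n$ there are additional errors $O(1/n)$, which are absorbed into $\ve$ below. Choose $t_0$ with $c(1-e^{-t_0})\ge b$. Start from the empty graph, and suppress births inside the blocks until time $t_0$.

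Let $W_t$ be the two-block solution of $\dot W=c\,\chi_t\odot e^{-W^2}-W$ with $W_0=0$. At time $t_0$ its values are $0$ and $c(1-e^{-t_0})$. So $W_t\to W_*$ by Lemma \ref{lem:stable}(b).

Closeness to $W_*$ in $L^2$ would not trap the chain by itself, because vertices could change sides a few at a time. We therefore control every row as well.

\begin{lemma}\label{lem:trap}
For every $\ve_0>0$, persistently for $t\ge0$, we have $\|Y_t-W_t\|\le\ve_0$.
\end{lemma}

\begin{proof}
Work on the event that the three bounds of Lemma \ref{lem:hydro} hold with a small $\ve$. The implied constants depend only on $c$. Let $\bar w$ solve $\dot{\bar w}=c\,\chi_t\odot e^{-w^2}-\bar w$ with $\bar w_0=0$. By Lemma \ref{lem:hydro}(b), $\|w-\bar w\|\le c\ve$. Let $\Pi$ denote averaging over the two blocks, and put
\[
\delta=\bar w-W,\qquad r_u=\Pi\,w(u,\cdot)-W(u,\cdot),\qquad\eta=\max_u\|r_u\|_\infty,\qquad\Lambda_t=c\,\chi_t\odot e^{-W_t^2}.
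\]
Then $\|w-W\|\le\|\delta\|_2+c\ve$, and $\Lambda_t\to W_*$ uniformly as $t\to\infty$.

Write $w^2-W^2=\Xi+(w-W)^2$, where $\Xi=(w-W)W+W(w-W)$. Since $W$ is a two-block kernel, $|\Xi|\le2c\eta$ pointwise. Also
\[
\|\Xi-\delta W-W\delta\|_2=O(\ve),\qquad\|(w-W)^2\|_2=O\big(\ve+\|\delta\|_2^2\big).
\]
Expanding the exponential, we obtain in $L^2$
\begin{equation}\label{eq:delta}
\dot\delta=-\delta-\Lambda_t\odot(\delta W+W\delta)+O\big(\ve+\eta\|\delta\|_2+\|\delta\|_2^2\big).
\end{equation}

Next, the row $w^2(u,\cdot)$ is within $c\|w-W\|$, in $L^2$, of $W^2(u,\cdot)+Wr_u$. The latter function is constant on each block. By Lemma \ref{lem:hydro}(c),
\[
\Pi\,O(u,\cdot)=\chi_t(u,\cdot)\exp\big(-W^2(u,\cdot)-Wr_u\big)+O\big(\ve+\|\delta\|_2\big).
\]
Since $\dot w=cO-w$, it follows that
\begin{equation}\label{eq:rows}
\dot r_u=-r_u-\Lambda_t(u,\cdot)\,Wr_u+O\big(\ve+\|\delta\|_2+\eta\|r_u\|_\infty\big).
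\end{equation}

Measure $\delta$ in $L^2$ with weight $1/W_*$, and $r_u$ in $L^2$ with weight $1/W_*(u,\cdot)$. On functions that are constant on the blocks, the latter norm is equivalent to the supremum norm. As $t\to\infty$, the linear parts of \eqref{eq:delta} and \eqref{eq:rows} converge to operators with quadratic forms
\[
-\int\Big[\int\frac{\delta(x,y)^2}{W_*(x,y)}\,dy+2\big\langle\delta(x,\cdot),W_*\delta(x,\cdot)\big\rangle\Big]dx
\]
and
\[
-\int\frac{r_u(y)^2}{W_*(u,y)}\,dy-\langle r_u,W_*r_u\rangle .
\]
Both are uniformly negative definite, by Lemma \ref{lem:stable}(a).

Hence there are $T_1$, $\eta_0>0$ and $\kappa'>0$, independent of $\ve$ and $n$, such that the following holds as long as $\eta$ and $\|\delta\|_2$ are at most $\eta_0$. Each of the two weighted norms grows at most at a bounded exponential rate before time $T_1$, and decays at rate $\kappa'$ after $T_1$, up to a forcing term. The forcing is $O(\ve)$ for $\delta$ and $O(\ve+\|\delta\|_2)$ for $r_u$. Both start from zero. So first $\|\delta\|_2=O(\ve)$, and then $\eta=O(\ve)$, uniformly in time.

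For small $\ve$ these bounds are less than $\eta_0$. By continuity they hold on the whole time interval. Together with Lemma \ref{lem:hydro}(a), they give $\|Y_t-W_t\|=O(\ve)$.
\end{proof}

\begin{thm}\label{thm:slow}
For $c>c_s$ there is $\gamma>0$ such that the Glauber dynamics for $\mu_n$ satisfies $\tmix\ge e^{\gamma\sqrt n}$ for all large $n$.
\end{thm}

\begin{proof}
Take two balanced partitions whose $\pm1$ indicator functions $\xi$ and $\xi'$ satisfy $\langle\xi,\xi'\rangle=O(1/n)$. Run the above process for each of them. From time $t_0$ on, both are copies of the Glauber dynamics.

Apply Lemma \ref{lem:trap} with $\ve_0=(b-a)/10$, at the time $t=e^{\gamma'\sqrt n}$ that it allows. With probability $1-o(1)$, the statistic $\langle\xi,Y_t\xi\rangle$ is within $\ve_0+o(1)$ of $-(b-a)/2$ for the first process, and within $\ve_0+o(1)$ of $0$ for the second. So the two laws are at total variation distance $1-o(1)$. If $t-t_0$ exceeded $\tmix$, this distance would be at most $1/2$.
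\end{proof}

Theorems \ref{thm:rapid} and \ref{thm:slow} together determine whether the dynamics is rapid or slow at every $c\neq c_s$. As in the first-order region of the Blume-Capel model \cite{KOT}, the slowdown begins when a second stable state appears at a positive distance from the first. Corollary \ref{cor:rate} shows that the equilibrium phase transition does not occur below $c_s$. Its exact location, the mixing time at $c=c_s$, and the exact order of $\log\tmix$ above $c_s$ are not determined here.

\end{document}
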